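\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{qu}[thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\epsilon}
\newcommand{\bs}{\backslash}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\II}{II}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\pr}{pr}

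\begin{document}

\title[Euler classes of hyperbolic vector bundles]{Euler classes of hyperbolic vector bundles over\\ closed hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct complete metrics of curvature $-1$ on vector bundles with nonzero rational Euler class over closed real hyperbolic manifolds of every dimension $k\ge2$. Such bundles were known in rank $2$ over surfaces (Gromov--Lawson--Thurston, Kuiper, Kapovich) and over $3$-manifolds (Belegradek). Our bundles have any even rank $r\le k$, which is the full possible range, and the base is a finite cover of any given closed arithmetic manifold of simplest type. We deduce that there are conformally flat sphere bundles with nonzero Euler class over these manifolds. We also obtain nearly Fuchsian representations of lattices of $\SO(k,1)$ that cannot be joined to a Fuchsian one through convex cocompact representations.
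\end{abstract}

\maketitle

\section{Introduction}

Call a vector bundle \emph{hyperbolic} if its total space has a complete Riemannian metric of constant curvature $-1$. Our main result is an existence theorem for such bundles.

\begin{thm}\label{thm:main}
Fix $2\le r\le k$ with $r$ even, and let $M$ be a closed arithmetic hyperbolic $k$-manifold of simplest type. For every $s\ge1$ there are a finite cover $M'\to M$, a nonzero class $e\in H^r(M';\Q)$, and oriented hyperbolic vector bundles $\xi_1,\dots,\xi_s$ of rank $r$ over $M'$ whose rational Euler classes are $e,2e,\dots,se$.

Moreover, given $\ep>0$, we can arrange that each holonomy $\rho_j:\pi_1(M')\to\SO_0(k+r,1)$ is convex cocompact and admits an equivariant smooth $(1+\ep)$-bi-Lipschitz embedding $\Hy^k\to\Hy^{k+r}$ whose second fundamental form has norm at most $\ep$.
\end{thm}

The manifolds of simplest type are those defined by quadratic forms over totally real fields; see \S\ref{sec:arith}. They exist in every dimension. Theorem \ref{thm:main} therefore determines the dimensions and ranks in which a hyperbolic bundle over a hyperbolic base can be rationally nontrivial.

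\begin{cor}\label{cor:range}
Fix $k\ge2$ and $r\ge1$. There is an oriented hyperbolic vector bundle of rank $r$ over a closed hyperbolic $k$-manifold with a nonzero rational characteristic class of positive degree if and only if $r$ is even and $r\le k$.
\end{cor}

We pause to compare these statements with earlier work.

By Anderson \cite{And87}, every vector bundle over a closed negatively curved manifold has a complete metric of pinched negative curvature. Constant curvature is much more restrictive. Over a fixed closed orientable hyperbolic manifold of dimension at least $3$, only finitely many orientable bundles of each rank are hyperbolic \cite[Thm.\ 1.4]{Bel98}. The obvious examples have a totally geodesic zero section. They are flat orthogonal bundles, so their rational characteristic classes vanish.

The first hyperbolic bundles with nonzero rational Euler class were plane bundles over surfaces, found by Gromov--Lawson--Thurston \cite{GLT88}, Kuiper \cite{Kui88} and Kapovich \cite{Kap89}. Bronstein \cite{Bro23} later found examples over surfaces whose zero section is minimal and nearly geodesic. Belegradek constructed plane bundles over certain hyperbolic $3$-manifolds; see \cite{Bel97} and \cite[Ex.\ 2.2]{Bel98}. To our knowledge, the existence problem has remained open for every hyperbolic base of dimension $k\ge4$; compare the list of known examples in the introduction of \cite{Bel20}. Theorem \ref{thm:main} settles it. For instance, it gives hyperbolic $8$-manifolds that are $\R^4$-bundles of nonzero Euler number over closed hyperbolic $4$-manifolds.

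We have no bound on the degree of $M'\to M$, because one step uses subgroup separability. We do compute the Euler class exactly. When $r=k$ this gives the following.

\begin{cor}\label{cor:ratio}
Let $M$ be as in Theorem \ref{thm:main}, with $k$ even. There is $c>0$ such that every rational number in $[-c,c]$ equals $\langle e(\xi),[M']\rangle/\chi(M')$ for some oriented finite cover $M'\to M$ and some oriented hyperbolic bundle $\xi$ of rank $k$ over $M'$.
\end{cor}

\vspace{.1in}
{\bf About the proof of Theorem \ref{thm:main}.} Suppose $r=2$. We take two totally geodesic hypersurfaces $Y_1,Y_2$ that cross at a constant angle $\theta\ne\pi/2$. We bend along both of them by a small angle $t$, in two perpendicular normal directions. The two bendings do not commute, so they do not define a representation. Our main observation (Lemma \ref{lem:relation}) is that the error is cancelled \emph{exactly} if the normal plane is also turned, in each of the four corners around $Y_1\cap Y_2$, by the angle $\delta$ with
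\[\sin\delta=\cos\theta\,\tan^2(t/2).\]
These turns accumulate along loops in the boundary of the manifold cut along $Y_1\cup Y_2$. If $\delta\in2\pi\Q$, we can make the accumulated turn trivial by passing to a finite cover. The result is a nearly Fuchsian representation whose Euler class is $2\delta/\pi$ times the dual of $Y_1\cap Y_2$. For larger $r$ we use $r/2$ mutually orthogonal pairs of hypersurfaces. The geometric cycle that appears is nonzero by the method of Millson--Raghunathan \cite{MR80}.

Bending along disjoint hypersurfaces goes back to Thurston. Johnson--Millson \cite{JM87} developed it in all dimensions and found obstructions to bending along hypersurfaces that cross. Piecewise geodesic surfaces whose Euler number is produced by twisting at the vertices are the basis of \cite{GLT88,Kui88}. For other work on bending along hypersurfaces that meet in codimension $2$, see \cite{MST23,Mon26}.

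\vspace{.1in}
{\bf Applications.} We give two further consequences.

{\it Flat conformal structures.} The examples of \cite{GLT88,Kui88,Kap89} show that nontrivial circle bundles over surfaces can be conformally flat. The same is now true over bases of every dimension.

\begin{cor}\label{cor:conformal}
For $M$ and $r$ as in Theorem \ref{thm:main}, some finite cover of $M$ carries a linear $S^{r-1}$-bundle with nonzero rational Euler class whose total space is conformally flat. This total space is the quotient of the domain of discontinuity of a convex cocompact group.
\end{cor}

{\it Deformation spaces.} A convex cocompact representation of $\pi_1(M')$ is \emph{Fuchsian} if it preserves a totally geodesic $\Hy^k$. The representations $\rho_j$ are metrically as close to Fuchsian as we like, but they are not deformations of Fuchsian representations.

\begin{cor}\label{cor:components}
The total spaces of $\xi_1,\dots,\xi_s$ are pairwise non-homeomorphic, and $\rho_1,\dots,\rho_s$ lie in distinct components of the space of convex cocompact representations $\pi_1(M')\to\SO_0(k+r,1)$. None of these components contains a Fuchsian representation. The same holds after restriction to any finite-index subgroup.
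\end{cor}

\vspace{.1in}
{\bf Section outline.} In \S\ref{sec:bend} we carry out the bending for an arbitrary cocompact lattice, under two hypotheses on a family of hyperplanes. In \S\ref{sec:arith} we verify these hypotheses for arithmetic lattices and prove Theorem \ref{thm:main}. The corollaries are proved in \S\ref{sec:app}.

\section{Bending along crossing hypersurfaces}\label{sec:bend}

This section contains the geometric part of the proof. It uses no arithmetic.

\subsection{Walls and labelings: the general setup}\label{sec:setup}

We view $\Hy^k$ as one sheet of $\{x\in\R^{k,1}:\ip xx=-1\}$. Fix a torsion-free cocompact lattice $\Ga<\SO_0(k,1)$ and an integer $m\ge1$. For $i=1,\dots,2m$, let $\cU_i$ be a $\Ga$-invariant set of unit spacelike vectors. Each $u\in\cU_i$ defines a \emph{wall of type $i$}, namely $u^\perp\cap\Hy^k$, with positive side $\{\ip xu>0\}$. Our first hypothesis is as follows.

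\begin{enumerate}
\item[($\dagger$)] The walls form a locally finite family, and distinct vectors of $\cU_i$ define disjoint walls. There are constants $c_1,\dots,c_m\in(0,1)$ such that, if the walls of $u\in\cU_i$ and $v\in\cU_j$ meet and $i<j$, then $\ip uv=c_a$ when $(i,j)=(2a-1,2a)$, and $\ip uv=0$ otherwise.
\end{enumerate}

In particular, the normals to the walls through any point are linearly independent. A \emph{cell} is a component of the complement of all the walls. A path is \emph{generic} if it starts and ends in cells and crosses walls transversely, one at a time.

Fix a cell $C_0$. Let $h_i(C)\in\Z$ be the signed number of walls of type $i$ crossed by a generic path from $C_0$ to the cell $C$. Then
\begin{equation}\label{eqn:height}
h_i(\ga C)=h_i(C)+\al_i(\ga)\qquad(\ga\in\Ga)
\end{equation}
for a homomorphism $\al_i:\Ga\to\Z$. The walls of type $i$ cover an embedded cooriented hypersurface $Y_i\subset\Ga\bs\Hy^k$, and $\al_i\in H^1(\Ga;\Z)$ is its dual class.

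{\bf Ridges, panels and corners.} Fix $a\in\{1,\dots,m\}$ and look only at the walls of types $2a-1$ and $2a$. An \emph{$a$-ridge} is a nonempty intersection of a wall of type $2a-1$ with a wall of type $2a$. By ($\dagger$), it meets no other wall of these two types. The $a$-ridges cut the walls of these two types into convex pieces, whose closures we call \emph{$a$-panels}. A panel $S$ has two \emph{sides}, the formal symbols $S^-$ and $S^+$, which face the negative and positive sides of its wall.

Consider the $a$-ridge defined by $u\in\cU_{2a-1}$ and $v\in\cU_{2a}$. A \emph{positive loop} around it is a small loop on which the signs of $(\ip xu,\ip xv)$ are, in order,
\[(-,-),\quad(+,-),\quad(+,+),\quad(-,+).\]
It crosses four panels. Within each of the four quadrants it runs from a side $\sigma$ of one panel to a side $\sigma'$ of the next. We call this a \emph{corner} and write $\sigma\to\sigma'$. For $d\ge1$, a \emph{$d$-labeling} is a function $\ell$ from the set of sides of all $a$-panels, $1\le a\le m$, to $\Z/d$ such that
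\begin{equation}\label{eqn:label}
\ell(\sigma')=\ell(\sigma)+1\qquad\text{for every corner }\sigma\to\sigma'.
\end{equation}
The group $\Ga$ permutes the sides and the corners. Here is the second hypothesis.

\begin{enumerate}
\item[($\ddagger$)] For every $d\ge1$, some finite-index subgroup of $\Ga$ preserves a $d$-labeling.
\end{enumerate}

The rest of this section proves the next theorem. It matters that $x_0$ does not depend on $d$ or $\Ga'$. Given ($\ddagger$), we can then choose $d$ so large that nonzero values of the $x_a$ are allowed.

\begin{thm}\label{thm:bend}
Assume $(\dagger)$ and set $n=k+2m$. For every $\ep>0$ there is $x_0>0$ with the following property. Let $\Ga'<\Ga$ be a finite-index subgroup that preserves a $d$-labeling, and let $x_1,\dots,x_m\in[0,x_0]\cap\frac4d\Z$. Then there are a faithful convex cocompact representation $\rho:\Ga'\to\SO_0(n,1)$ and a $\rho$-equivariant smooth embedding $f:\Hy^k\to\Hy^n$ such that:
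\begin{enumerate}
\item[(a)] $f$ is $(1+\ep)$-bi-Lipschitz and $|\II_f|\le\ep$.
\item[(b)] Let $\nu\to\Ga'\bs\Hy^k$ be the normal bundle of $f$. Then $\rho(\Ga')\bs\Hy^n$ is diffeomorphic to the total space of $\nu$. The quotient of the domain of discontinuity of $\rho(\Ga')$ is diffeomorphic to the unit sphere bundle of $\nu$.
\item[(c)] $\nu\cong L_1\oplus\dots\oplus L_m$, where $L_a$ is an oriented plane bundle with
\[e(L_a)=x_a\,\al_{2a-1}\cup\al_{2a}\in H^2(\Ga';\Q).\]
\end{enumerate}
\end{thm}

\subsection{A relation in $\SO(4)$}

For orthonormal spacelike vectors $x,y$, let $R(x,y;t)$ be the rotation of their span that sends $x$ to $x\cos t+y\sin t$, extended by the identity on the orthogonal complement.

\begin{lem}\label{lem:relation}
Let $\Pi\oplus N$ be an orthogonal sum of Euclidean planes. Let $u,v\in\Pi$ be unit vectors, and let $n_1,n_2$ be an orthonormal basis of $N$. For $|t|<\pi$ set
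\[A=R(u,n_1;t),\qquad B=R(v,n_2;t),\qquad Z=R(n_1,n_2;-\delta).\]
If $\sin\delta=\ip uv\tan^2(t/2)$, then
\[AZBZA^{-1}ZB^{-1}Z=1.\]
\end{lem}

\begin{proof}
Let $J$ act by $-1$ on $\Pi$ and by $1$ on $N$. Conjugation by $J$ inverts $A$ and $B$ and fixes $Z$. So the word in the statement equals $(AZBZJ)^2$.

Identify $\Pi\oplus N$ with the quaternions so that $u=1$, $v=e^{\qi\theta}$, $n_1=\qj$ and $n_2=\qk$. A pair of unit quaternions $(p,q)$ acts by $w\mapsto pwq^{-1}$. Write $\mathsf c=\cos(t/2)$, $\mathsf s=\sin(t/2)$ and $z=e^{-\qi\delta/2}$. The rotation $R(x,y;t)$ is represented by $(\mathsf c+\mathsf s\,y\bar x,\ \mathsf c-\mathsf s\,\bar xy)$. Hence
\[A=(\mathsf c+\mathsf s\qj,\ \mathsf c-\mathsf s\qj),\qquad
B=(\mathsf c+\mathsf se^{\qi\theta}\qk,\ \mathsf c-\mathsf se^{-\qi\theta}\qk),\qquad
Z=(z,z),\qquad J=(\qi,-\qi).\]
Let $(p,q)$ be the product that represents $AZBZJ$. Recall that $\qj w=\bar w\qj$ for $w\in\C=\R+\R\qi$. With respect to the decomposition $\C\oplus\C\qj$, the $\C$-components of $p$ and $q$ are therefore
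\[\big(\mathsf c^2z+\mathsf s^2\bar ze^{-\qi\theta}\qi\big)z\qi=\qi\,\mathsf c^2e^{-\qi\delta}-\mathsf s^2e^{-\qi\theta}
\qquad\text{and}\qquad
-\big(\qi\,\mathsf c^2e^{-\qi\delta}-\mathsf s^2e^{\qi\theta}\big).\]
Their real parts are $\pm(\mathsf c^2\sin\delta-\mathsf s^2\cos\theta)=0$. Thus $p^2=q^2=-1$, and $(-1,-1)$ acts trivially.
\end{proof}

\subsection{The representation}\label{sec:rep}

Fix $\Ga'$, a $\Ga'$-invariant $d$-labeling $\ell$, and $x_1,\dots,x_m$ as in Theorem \ref{thm:bend}. We assume $x_0\le1$. Define $\delta_a\in[0,\pi/2]$ and $t_a\in[0,\pi)$ by
\[\delta_a=\tfrac\pi2x_a,\qquad\sin\delta_a=c_a\tan^2(t_a/2),\]
and put $t=\max_at_a$. Then $t\to0$ as $x_0\to0$, and $\delta_a=O(t^2)$.

Write $\R^{n,1}=\R^{k,1}\oplus N$, where $N$ has orthonormal basis $n_1,\dots,n_{2m}$. Let $\Ga$ act trivially on $N$, and let $N_a$ be the span of $n_{2a-1}$ and $n_{2a}$. Set
\[Z_a^{y}=R(n_{2a-1},n_{2a};-y\delta_a).\]
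Since $d\delta_a\in2\pi\Z$, this makes sense for $y\in\R/d\Z$. For $y\in(\R/d\Z)^m$ we write $Z^y=\prod_aZ_a^{y_a}$.

Let $S$ be an $a$-panel contained in the wall of $u\in\cU_i$. Define
\begin{equation}\label{eqn:b}
b_S=Z_a^{\ell(S^-)}\;R(u,n_i;t_a)\;Z_a^{-\ell(S^+)}\in\SO_0(n,1).
\end{equation}
For a generic path $p$, let $g(p)$ be the product, from left to right, of one factor for each panel that $p$ crosses. The factor is $b_S$ for a crossing from $S^-$ to $S^+$, and $b_S^{-1}$ for a crossing in the other direction.

\begin{lem}\label{lem:cocycle}
The element $g(p)$ depends only on the cells in which $p$ starts and ends.
\end{lem}

\begin{proof}
Since $\Hy^k$ is simply connected, general position reduces the claim to showing $g(p)=1$ for a small loop $p$ around a point that lies on exactly two walls. There are two cases.

Suppose the walls have types $2a-1$ and $2a$. We may assume that $p$ is a positive loop starting in the quadrant $(-,-)$. Let $A$ and $B$ be the middle factors of (\ref{eqn:b}) for the two walls. A crossing from a side $\sigma$ to the opposite side $\bar\sigma$ contributes $Z_a^{\ell(\sigma)}RZ_a^{-\ell(\bar\sigma)}$, where $R$ is successively $A,B,A^{-1},B^{-1}$. By (\ref{eqn:label}), the two powers of $Z_a$ that belong to a corner multiply to $Z_a$. So $g(p)$ is conjugate to $AZ_aBZ_aA^{-1}Z_aB^{-1}Z_a$, which is trivial by Lemma \ref{lem:relation}.

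Otherwise, the point lies in the interiors of an $a$-panel $S$ and an $a'$-panel $S'$ with $a\ne a'$. Then $g(p)$ is a commutator of $b_S^{\pm1}$ and $b_{S'}^{\pm1}$. Let $u,u'$ be the normals to the two walls. The subspaces $\R u\oplus N_a$ and $\R u'\oplus N_{a'}$ are orthogonal by ($\dagger$). Each of $b_S,b_{S'}$ is the identity on the orthogonal complement of its own subspace, so they commute.
\end{proof}

Write $g(C,C')=g(p)$ for a generic path $p$ from $C$ to $C'$, and write $g_C=g(C_0,C)$. Because $\ell$ is invariant, $g(\ga C,\ga C')=\ga g(C,C')\ga^{-1}$ for $\ga\in\Ga'$. Define
\[\rho(\ga)=g_{\ga C_0}\,\ga\qquad(\ga\in\Ga').\]
For every cell $C$ we then have
\begin{equation}\label{eqn:equiv}
g_{\ga C}\,\ga=\rho(\ga)\,g_C.
\end{equation}
Taking $C=\ga'C_0$ shows that $\rho:\Ga'\to\SO_0(n,1)$ is a homomorphism.

\subsection{Smoothing, and the proof of Theorem \ref{thm:bend}(a),(b)}

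Let $\phi_C$ be the convolution of the indicator function of $C$ with a fixed smooth, nonnegative, compactly supported radial kernel of integral $1$. The functions $\phi_C$ form a locally finite smooth partition of unity, and $\phi_{\ga C}(\ga x)=\phi_C(x)$ for all $\ga\in\Ga$. Define
\[\tilde f(x)=\sum_C\phi_C(x)\,g_Cx,\qquad f(x)=\frac{\tilde f(x)}{\sqrt{-\ip{\tilde f(x)}{\tilde f(x)}}}.\]
The vector $\tilde f(x)$ is a convex combination of points of $\Hy^n$, so it is timelike and $f:\Hy^k\to\Hy^n$ is smooth. By (\ref{eqn:equiv}), $f$ is $\rho$-equivariant.

{\bf A uniform estimate.} Fix a closed ball $K\subset\Hy^k$ with $\Ga K=\Hy^k$. Let $\mathcal C$ be the finite set of cells $C$ for which the support of $\phi_C$ meets $K$. For each $C\in\mathcal C$, fix a generic path $p_C$ from $C_0$ to $C$. From now on, implied constants depend only on $\Ga$, the walls, and these choices. They do not depend on $d$, $\Ga'$ or $\ell$, nor on the element $\ga$ below.

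Let $\ga$ be any element of $\Ga$, not necessarily in $\Ga'$, and put $\kappa_\ga=g_{\ga C_0}\ga$. For $C\in\mathcal C$ we have
\[\kappa_\ga^{-1}g_{\ga C}\,\ga=\ga^{-1}g(\ga p_C)\,\ga.\]
This is the same word as $g(p_C)$, except for the exponents of the $Z_a$. Its length is bounded. The vectors $u$ that occur in it belong to a fixed finite set, so each factor $R(u,n_i;t_a)^{\pm1}$ is $1+O(t)$. The remaining factors lie in the compact group $\SO(N)$.

For a generic path $p$, define $w(p)\in(\Z/d)^m$ by
\[w(p)_a=\sum\big(\ell(\text{side before the crossing})-\ell(\text{side after the crossing})\big),\]
where the sum is over the crossings of $a$-panels. Deleting the factors $R(u,n_i;t_a)^{\pm1}$ from $g(p)$ leaves $Z^{w(p)}$. Therefore
\begin{equation}\label{eqn:estimate}
\kappa_\ga^{-1}g_{\ga C}\,\ga=Z^{w(\ga p_C)}+O(t)\qquad(\ga\in\Ga,\ C\in\mathcal C).
\end{equation}

The rotations $Z^{w}$ fix $\R^{k,1}$ pointwise. Hence the map
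\[y\longmapsto\kappa_\ga^{-1}\tilde f(\ga y)=\sum_{C\in\mathcal C}\phi_C(y)\,\kappa_\ga^{-1}g_{\ga C}\,\ga y\]
differs from the inclusion $K\subset\R^{n,1}$ by $O(t)$ in the $C^2$ norm. The same is then true of $\kappa_\ga^{-1}\circ f\circ\ga$. Since $\kappa_\ga$ and $\ga$ are isometries, we conclude that for small $t$ the map $f$ is an immersion, its induced metric is $(1+O(t))$-bi-Lipschitz to the hyperbolic metric, and $|\II_f|=O(t)$.

The next lemma is well known; compare Uhlenbeck \cite{Uhl83} for surfaces in $\Hy^3$. We include a proof that works in any codimension.

\begin{lem}\label{lem:small}
Let $f:\Hy^k\to\Hy^n$ be an immersion, and give its domain the induced metric. Suppose that this metric is complete and that $|\II_f(X,X)|\le\eta|X|^2$ for some $\eta<1$. Then the normal exponential map is a diffeomorphism onto $\Hy^n$, and
\[\operatorname{dist}(f(x),f(y))\ge\sqrt{1-\eta^2}\,\operatorname{dist}(x,y).\]
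Sending a unit normal vector to the endpoint of its geodesic ray gives a diffeomorphism from the unit normal bundle onto $\partial\Hy^n\setminus\Lambda$, where $\Lambda$ is the set of limit points of $f(\Hy^k)$.
\end{lem}

\begin{proof}
Give the normal bundle the complete metric determined by the normal connection. For a unit normal $v$ at $x$, with shape operator $\mathcal S_v$, the exponential map sends $\tau v$ to $f(x)\cosh\tau+v\sinh\tau$. Its differential sends the horizontal lift of $X$ to $df(X\cosh\tau-\mathcal S_vX\sinh\tau)$. This vector has length at least
\[(\cosh\tau-\eta\sinh\tau)|X|\ge\sqrt{1-\eta^2}\,|X|.\]
Vertical vectors are not shortened, and their images are orthogonal to the images of horizontal vectors. So the exponential map is a local diffeomorphism and the pulled-back metric is complete. It is therefore a covering of $\Hy^n$, hence a diffeomorphism. The same estimate shows that the resulting projection $\Hy^n\to\Hy^k$ is $(1-\eta^2)^{-1/2}$-Lipschitz, which gives the distance inequality.

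The endpoint map is $v\mapsto[f(x)+v]$. It is a local diffeomorphism because $1-\mathcal S_v$ is invertible. Given a future null vector $\zeta$, consider the positive function $\beta=-\ip f\zeta$. Its critical points correspond bijectively to the preimages of $[\zeta]$. The component of $\zeta$ orthogonal to $f(x)$ has length $\beta(x)$, so
\[\Hess\beta(X,X)=\beta|X|^2-\ip{\II_f(X,X)}\zeta\ge(1-\eta)\beta|X|^2.\]
Thus $\beta$ has at most one critical point, and such a point is a global minimum. If $[\zeta]\notin\Lambda$, then $\beta\to\infty$ at infinity and the minimum exists. If $[\zeta]\in\Lambda$, then a ray toward $[\zeta]$ stays within bounded distance of the quasiconvex set $f(\Hy^k)$. In that case $\inf\beta=0$ and there is no minimum.
\end{proof}

For small $x_0$, Lemma \ref{lem:small} applies to our map $f$ with $\eta=O(t)$. This proves (a). In particular, the orbit map of $\rho$ is a quasi-isometric embedding. As $\Ga'$ is torsion-free, $\rho$ is faithful and convex cocompact, with limit set $\Lambda$. Both diffeomorphisms of Lemma \ref{lem:small} are equivariant, which proves (b).

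\subsection{The Euler class, and the proof of Theorem \ref{thm:bend}(c)}

We will write down a frame of the normal bundle over $\Hy^k$ and compute how $\Ga'$ acts on it.

Put $h_i(x)=\sum_C\phi_C(x)h_i(C)$. By (\ref{eqn:height}), $h_i(\ga x)=h_i(x)+\al_i(\ga)$, so $dh_i$ descends to a closed form that represents $\al_i$. We group these functions into vectors
\[h=(h_1,h_3,\dots,h_{2m-1}),\qquad h'=(h_2,h_4,\dots,h_{2m}),\]
and define $\al,\al':\Ga\to\Z^m$ in the same way. Products of such vectors are taken coordinatewise.

For a generic path $p$ that visits the cells $C^0,\dots,C^l$ in order, set
\[I(p)=\sum_{j=1}^l h(C^{j-1})\big(h'(C^j)-h'(C^{j-1})\big)\in\Z^m.\]
Both $I$ and $w$ are additive under concatenation and change sign under reversal. For $I$ this holds because $h_{2a-1}$ does not change across a wall of type $2a$.

Consider the two kinds of small loops from the proof of Lemma \ref{lem:cocycle}. For a positive loop around an $a$-ridge, $I_a=1$, and $w_a=4$ by (\ref{eqn:label}); the other coordinates vanish. For a loop of the second kind, $I=0$ and $w=0$. So $w-4I$ vanishes on all generic loops. Hence there is a function $\mu$ from the set of cells to $(\Z/d)^m$ with $\mu(C_0)=0$ and
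\begin{equation}\label{eqn:mu}
w(p)-4I(p)=\mu(C')-\mu(C)
\end{equation}
for every generic path $p$ from $C$ to $C'$.

Let $p$ run from $C_0$ to $C$, and let $\ga\in\Ga$. By (\ref{eqn:height}), $I(\ga p)=I(p)+\al(\ga)h'(C)$. Applying (\ref{eqn:mu}) to $\ga p$ gives
\begin{equation}\label{eqn:w}
w(\ga p)=\mu(\ga C)-\mu(\ga C_0)+4I(p)+4\al(\ga)h'(C).
\end{equation}
Define functions with values in $(\R/d\Z)^m$ by
\[\lambda_C(x)=\mu(C)+4h(C)\big(h'(C)-h'(x)\big),\qquad
j(\ga,x)=\mu(\ga C_0)-4\al(\ga)h'(x).\]
Then (\ref{eqn:w}) can be rewritten as
\begin{equation}\label{eqn:lambda}
\lambda_{\ga C}(\ga x)=w(\ga p)+j(\ga,x)-4I(p)+4h(C)\big(h'(C)-h'(x)\big).
\end{equation}
If $\ga\in\Ga'$, then $w(\ga p)=w(p)=\mu(C)+4I(p)$, and so
\begin{equation}\label{eqn:automorphy}
\lambda_{\ga C}(\ga x)=\lambda_C(x)+j(\ga,x)\qquad(\ga\in\Ga').
\end{equation}

Let $\nu_x\subset\R^{n,1}$ be the normal space of $f$ at $x$, and let $\pr_x$ be the orthogonal projection onto it. Define
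\[\Phi_x=\pr_x\circ\sum_C\phi_C(x)\,g_C\,Z^{-\lambda_C(x)}\Big|_N\ :\ N\longrightarrow\nu_x.\]

{\it Claim.} If $x_0$ is small enough, then every $\Phi_x$ is an isomorphism.

{\it Proof of Claim.} Write $x=\ga y$ with $\ga\in\Ga$ and $y\in K$. Apply (\ref{eqn:lambda}) at the point $y$, with $C\in\mathcal C$ and $p=p_C$. The last two terms are bounded real vectors, and $\delta_a=O(t^2)$. Hence
\[Z^{-\lambda_{\ga C}(x)}=Z^{-w(\ga p_C)-j(\ga,y)}+O(t).\]
Since $\ga$ acts trivially on $N$, the estimate (\ref{eqn:estimate}) now gives
\[\kappa_\ga^{-1}g_{\ga C}\,Z^{-\lambda_{\ga C}(x)}\big|_N=Z^{-j(\ga,y)}\big|_N+O(t).\]
The main term is an isometry of $N$ that does not depend on $C$. Also, $\kappa_\ga^{-1}\nu_x$ is within $O(t)$ of $N$, because $\kappa_\ga^{-1}\circ f\circ\ga$ is $C^1$-close to the inclusion on $K$. So $\kappa_\ga^{-1}\Phi_x$ is within $O(t)$ of an isometry of $N$. This proves the claim.

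By (\ref{eqn:equiv}) and (\ref{eqn:automorphy}),
\[\Phi_{\ga x}\circ Z^{j(\ga,x)}=\rho(\ga)\circ\Phi_x\qquad(\ga\in\Ga').\]
So $\nu$ is the quotient of $\Hy^k\times N$ by the action $\ga\cdot(x,v)=(\ga x,Z^{j(\ga,x)}v)$. This action preserves each $N_a$, which gives a splitting $\nu\cong L_1\oplus\dots\oplus L_m$.

Identify $N_a$ with $\C$ by $n_{2a-1}=1$ and $n_{2a}=\qi$. Then $\ga$ acts on the fiber by $e^{-\qi\delta_aj_a(\ga,x)}$. Consider the $1$-form $\omega=-4\delta_a\,h_{2a-1}\,dh_{2a}$. It satisfies
\[\ga^*\omega-\omega=-4\delta_a\,\al_{2a-1}(\ga)\,dh_{2a}=\delta_a\,dj_a(\ga,\cdot).\]
This says that the unitary connection with connection form $\qi\omega$ is $\Ga'$-invariant, so it descends to $L_a$. Its first Chern form is
\[-\frac1{2\pi}\,d\omega=\frac{2\delta_a}\pi\,dh_{2a-1}\wedge dh_{2a}=x_a\,dh_{2a-1}\wedge dh_{2a}.\]
This proves (c) and completes the proof of Theorem \ref{thm:bend}. \qed

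\section{Walls for arithmetic $\Ga<\SO(k,1)$}\label{sec:arith}

We now prove Theorem \ref{thm:main}. Let $F\subset\R$ be a totally real number field with ring of integers $\cO$. Let $q(x)=\ip xx$ be a quadratic form on $F^{k+1}$ whose Gram matrix has entries in $\cO$. Assume that $q$ has signature $(k,1)$ and is positive definite under every other embedding of $F$ in $\R$. Then $\SO_0(q,\cO)=\SO(q,\cO)\cap\SO_0(k,1)$ is a lattice. A hyperbolic manifold $M$ is \emph{arithmetic of simplest type} if $\pi_1(M)$ is commensurable with such a lattice, after conjugation. Our $M$ is closed, so $q$ is anisotropic over $F$.

We must find a finite-index subgroup $\Ga<\pi_1(M)$ and walls for it with three properties: ($\dagger$) holds, the product of the classes $\al_i$ is nonzero, and ($\ddagger$) holds. These are arranged in \S\ref{sec:walls}, \S\ref{sec:signs} and \S\ref{sec:labels}, respectively.

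\subsection{Choosing the walls}\label{sec:walls}

Write $r=2m$. Choose pairwise orthogonal vectors $e_1,\dots,e_k\in\cO^{k+1}$ with $q(e_i)>0$. Put $v_{2a}=e_{2a-1}+e_{2a}$ for $1\le a\le m$, and put $v_i=e_i$ for all other $i\le k$. Then
\[c_a:=\frac{\ip{v_{2a-1}}{v_{2a}}}{|v_{2a-1}|\,|v_{2a}|}\in(0,1),\]
and all other pairs of distinct $v_i$ are orthogonal. The hyperplanes $v_1^\perp,\dots,v_k^\perp$ meet in one point $o\in\Hy^k$.

For a nonzero ideal $\fa\subset\cO$, let $\Ga(\fa)<\SO_0(q,\cO)$ be the principal congruence subgroup of level $\fa$. We say that a statement holds for \emph{deep} $\fa$ if it holds for all nonzero $\fa$ contained in some fixed nonzero ideal. The next lemma is the usual congruence argument; compare \cite{Mil76}.

\begin{lem}\label{lem:separate}
Fix $D>0$. For deep $\fa$ the following holds. If the hyperplanes orthogonal to $v\in\Ga(\fa)v_i$ and $v'\in\Ga(\fa)v_j$ are at distance at most $D$, then $\ip v{v'}=\ip{v_i}{v_j}$. If in addition $i=j$, then $v=v'$.
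\end{lem}

\begin{proof}
The distance bound gives $|\ip v{v'}|\le|v_i||v_j|\cosh D$. The other Galois conjugates of $\ip v{v'}$ are bounded in terms of $v_i$ and $v_j$, by the Cauchy--Schwarz inequality. So the algebraic integer $\ip v{v'}-\ip{v_i}{v_j}$ lies in a finite set that is independent of $\fa$. It also lies in $\fa$, so it is zero for deep $\fa$. If $i=j$, it follows that $q(v-v')=0$, and $v=v'$ because $q$ is anisotropic.
\end{proof}

\subsection{Signs of intersections}\label{sec:signs}

We use the spinor norm to make all $k$-fold intersections have the same sign, as in Millson--Raghunathan \cite[\S4]{MR80}. The step of excluding a finite list of spinor norms one prime at a time is also used in \cite[\S3.2]{Tsh21}.

\begin{lem}\label{lem:signs}
For deep $\fa$ the following holds. Suppose that $v_i'\in\Ga(\fa)v_i$ for $i=1,\dots,k$, and that $x\in\Hy^k$ is orthogonal to every $v_i'$. Then $(x,v_1',\dots,v_k')$ and $(o,v_1,\dots,v_k)$ are bases of $\R^{k,1}$ with the same orientation.
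\end{lem}

\begin{proof}
By Lemma \ref{lem:separate}, we may assume that the $v_i'$ and the $v_i$ have the same Gram matrix. By Witt's theorem there is $g\in\SO(q,F)$ with $gv_i=v_i'$ for all $i$. Then $go=\pm x$, so it is enough to show that $g$ preserves $\Hy^k$.

First we bound the denominators of $g$. Let $\Delta$ be the determinant of the Gram matrix of $q$. Define $v_0$ by
\[\ip{v_0}y=\Delta\cdot\det(y,v_1,\dots,v_k)\qquad\text{for all }y,\]
and define $v_0'$ from the $v_i'$ in the same way. Then $gv_0=v_0'$. The coordinates of $v_0$ are polynomials over $\cO$ in those of $v_1,\dots,v_k$. So $v_0$ and $v_0'$ are integral and congruent modulo $\fa$. Put $\Delta'=\det(v_0,\dots,v_k)\ne0$. Since $(g-1)v_i\in\fa\,\cO^{k+1}$ for $0\le i\le k$,
\begin{equation}\label{eqn:denominator}
\text{the entries of }g-1\text{ lie in }(\Delta')^{-1}\fa.
\end{equation}

If $g$ is the product of the reflections in $y_1,\dots,y_l\in F^{k+1}$, its spinor norm is $\vartheta(g)=\prod q(y_i)\in F^\times/(F^\times)^2$. Let $\fp$ be a prime that does not divide $2\Delta\Delta'$. Then $q$ is unimodular over $\cO_\fp$ and $g\in\SO(q,\cO_\fp)$, so $\vartheta(g)$ has even valuation at $\fp$ \cite[92:5]{OM00}. The square classes with even valuation at all such $\fp$ form a group $\Theta$ that does not depend on $\fa$. It is finite, by the unit theorem and the finiteness of the class group.

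For each nontrivial class in $\Theta$, choose a prime $\fp$ at which it is not a local square \cite[65:15]{OM00}. The kernel of the spinor norm on $\SO(q,F_\fp)$ is open, since it is the image of the spin group. Take $\fa$ divisible by a high power of each chosen prime. By (\ref{eqn:denominator}), $\vartheta(g)$ is then a square at each of these primes, so $\vartheta(g)=1$.

In particular, an even number of the $y_i$ are timelike. A reflection exchanges the two sheets of $\{q=-1\}$ exactly when its vector is timelike. So $g$ preserves $\Hy^k$.
\end{proof}

Fix $D$, to be specified in \S\ref{sec:labels} in terms of $c_1,\dots,c_m$ only. Choose $\fa$ as in Lemmas \ref{lem:separate} and \ref{lem:signs}, and set
\[\Ga=\pi_1(M)\cap\Ga(\fa),\qquad\cU_i=\Ga\cdot\frac{v_i}{|v_i|}\quad(1\le i\le k).\]
By Lemma \ref{lem:separate}, distinct vectors of $\cU_i$ define walls that are more than $D$ apart, and $\cU_1,\dots,\cU_{2m}$ satisfy ($\dagger$).

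For each $i\le k$ we get a cooriented hypersurface $Y_i$ in the oriented manifold $\Ga\bs\Hy^k$, with dual class $\al_i$. By Lemma \ref{lem:signs}, the intersection $Y_1\cap\dots\cap Y_k$ is transverse and all its points have the same sign. It contains the image of $o$. So $\al_1\cup\dots\cup\al_k$ is nonzero in rational cohomology, and therefore
\begin{equation}\label{eqn:cup}
\al_1\cup\dots\cup\al_r\ne0\quad\text{in }H^r(\Ga;\Q).
\end{equation}
The walls of type $i>r$ are not used again.

\subsection{Labelings}\label{sec:labels}

We use the following separability theorem.

\begin{thm}[Bergeron--Haglund--Wise \cite{BHW11}]\label{thm:bhw}
Let $\Ga<\SO(k,1)$ be an arithmetic lattice of simplest type. Every finitely generated, geometrically finite subgroup of $\Ga$ is an intersection of finite-index subgroups of $\Ga$.
\end{thm}

We also need a standard fact about broken geodesics. Given $c<1$, there is $D$ such that the following paths in $\Hy^k$ are uniform quasi-geodesics: broken geodesics whose angles have cosine at most $c$, and whose segments, except possibly the first and last, have length at least $D$. Indeed, by the law of cosines, the length of such a path with one break exceeds the distance between its endpoints by an amount bounded in terms of $c$. The local-to-global principle for quasi-geodesics \cite[Ch.\ 3]{CDP90} then applies. We take this $D$ for $c=\max_ac_a$.

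\begin{prop}\label{prop:label}
The group $\Ga$ and the sets $\cU_1,\dots,\cU_{2m}$ satisfy $(\ddagger)$.
\end{prop}

\begin{proof}
Fix $d$. We can treat each $a$ separately and then intersect the resulting subgroups, so fix $a$ as well. Let $\mathcal G$ be the directed graph whose vertices are the sides of $a$-panels and whose edges are the corners.

Take one copy of a panel for each of its two sides. For each corner $\sigma\to\sigma'$, glue the copies for $\sigma$ and $\sigma'$ along the ridge of that corner. A side, together with a ridge in the boundary of its panel, determines exactly one corner. So the result is a hyperbolic $(k-1)$-manifold $X$ without boundary. The natural map $X\to\Hy^k$ is $\Ga$-equivariant and proper. Hence $\Ga\bs X$ is compact and $X$ is complete. The components $X_T$ of $X$ correspond to the components $T$ of $\mathcal G$, and they fall into finitely many $\Ga$-orbits.

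{\it Claim.} Each $T$ is a tree, and its stabilizer $\Ga_T<\Ga$ is convex cocompact.

{\it Proof of Claim.} Panels and ridges are convex. So $\pi_1(X_T)=\pi_1(T)$, and the universal cover $\widetilde X_T\cong\Hy^{k-1}$ is a tree of panels. Consider a geodesic segment in $\widetilde X_T$ whose endpoints do not lie on ridges. Its image in $\Hy^k$ is a broken geodesic with breaks on ridges.

Two distinct $a$-ridges lie in distinct walls of a common type, so they are more than $D$ apart. Thus every segment except the first and last has length greater than $D$. At a break on a ridge $V$, the backward and forward unit tangent vectors have the form $-y+\tau\mathbf n$ and $y+\tau\mathbf n'$. Here $y$ is tangent to $V$, we have $|y|^2+\tau^2=1$, and $\mathbf n,\mathbf n'$ are the inward unit normals to $V$ in the two panels. Since $\ip{\mathbf n}{\mathbf n'}=\pm c_a$, the cosine of the angle at the break is
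\[-|y|^2\pm\tau^2c_a\le c_a.\]
By the choice of $D$, the map $\widetilde X_T\to\Hy^k$ is a quasi-isometric embedding.

This map is constant on the orbits of $\pi_1(X_T)$. Those orbits are therefore bounded, and $\pi_1(X_T)$ is finite. It is also free, so it is trivial and $T$ is a tree. Finally, $\Ga_T$ acts properly and cocompactly on $X_T=\widetilde X_T$. So it is finitely generated and its orbit map to $\Hy^k$ is a quasi-isometric embedding. This proves the claim.

Since $T$ is a tree, there is a function $\ell_T$ from its vertices to $\Z$ that increases by $1$ along each directed edge. It is unique up to an additive constant. So there is a homomorphism $\chi_T:\Ga_T\to\Z$ with $\ell_T\circ\ga=\ell_T+\chi_T(\ga)$.

The subgroup $\chi_T^{-1}(d\Z)$ has finite index in $\Ga_T$, so it is convex cocompact. Use Theorem \ref{thm:bhw} to separate it from representatives of its finitely many nontrivial cosets in $\Ga_T$. This gives a finite-index subgroup of $\Ga$ whose intersection with $\Ga_T$ is $\chi_T^{-1}(d\Z)$. Do this for one $T$ in each $\Ga$-orbit, and let $\Ga'$ be a finite-index normal subgroup of $\Ga$ contained in all the resulting subgroups.

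By normality, $\chi_T(\Ga'\cap\Ga_T)\subset d\Z$ for every component $T$. In other words, the stabilizer of $T$ in $\Ga'$ preserves $\ell_T$ modulo $d$. Define $\ell=\ell_T\bmod d$ on one component in each $\Ga'$-orbit, and extend $\ell$ by $\Ga'$-invariance. The result is well defined and satisfies (\ref{eqn:label}).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Fix $s$ and $\ep$. Take $\Ga$ and the walls constructed above, and let $x_0$ be given by Theorem \ref{thm:bend}. Choose $d$ with $4s/d\le x_0$. By Proposition \ref{prop:label}, some finite-index subgroup $\Ga'<\Ga$ preserves a $d$-labeling. Put $M'=\Ga'\bs\Hy^k$.

For $j=1,\dots,s$, apply Theorem \ref{thm:bend} with $x_1=4j/d$ and $x_2=\dots=x_m=4/d$. We obtain a representation $\rho_j$ and a hyperbolic bundle $\xi_j=L_1\oplus\dots\oplus L_m$ over $M'$ with
\[e(\xi_j)=je,\qquad\text{where}\quad e=(4/d)^m\,\al_1\cup\dots\cup\al_r.\]
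Pulling back to a finite cover is injective on rational cohomology, so $e\ne0$ by (\ref{eqn:cup}). The last assertion of the theorem follows from Theorem \ref{thm:bend}(a). \qed

\section{Applications}\label{sec:app}

\subsection{Characteristic classes}

\begin{proof}[Proof of Corollary \ref{cor:range}]
The form $-\sqrt2\,y_0^2+y_1^2+\dots+y_k^2$ over $\Q(\sqrt2)$ gives closed manifolds of simplest type in every dimension. So the condition is sufficient by Theorem \ref{thm:main}.

Conversely, let $\xi$ be an oriented hyperbolic bundle over a closed hyperbolic manifold $M$, with total space $E$. The Pontryagin forms of a metric of constant curvature vanish, and $TE|_M\cong TM\oplus\xi$. So the rational Pontryagin classes of $\xi$ vanish. These classes and the Euler class generate the ring of rational characteristic classes. The rational Euler class vanishes if $r$ is odd or $r>k$.
\end{proof}

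\begin{proof}[Proof of Corollary \ref{cor:ratio}]
Take $r=k$, let $\Ga$ be as in \S\ref{sec:arith}, and put $M_0=\Ga\bs\Hy^k$. By (\ref{eqn:cup}) and the Gauss--Bonnet theorem,
\[b=\langle\al_1\cup\dots\cup\al_k,[M_0]\rangle/\chi(M_0)\]
is a nonzero rational number. Any rational numbers $x_1,\dots,x_m\in[0,x_0]$ lie in $\frac4d\Z$ for some $d$. Proposition \ref{prop:label} and Theorem \ref{thm:bend} then give a hyperbolic bundle $\xi$ over a finite cover $M'$ of $M_0$ with
\[\langle e(\xi),[M']\rangle/\chi(M')=x_1\cdots x_m\,b.\]
Fix positive rational values of $x_2,\dots,x_m$ and let $x_1$ vary. Reversing the orientation of $\xi$ gives the other sign.
\end{proof}

\subsection{Conformal structures and deformation spaces}

Corollary \ref{cor:conformal} follows from Theorem \ref{thm:bend}(b), applied to the representations built in the proof of Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:components}]
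Put $\Ga'=\pi_1(M')$ and $n=k+r$. For a convex cocompact representation $\rho:\Ga'\to\SO_0(n,1)$, let $E_\rho=\rho(\Ga')\bs\Hy^n$. Let $e(\rho)$ be the image of $[M']$ under
\[H_k(\Ga';\Z)=H_k(E_\rho;\Z)\cong H^r_c(E_\rho;\Z)\longrightarrow H^r(E_\rho;\Z)=H^r(\Ga';\Z).\]
If $E_\rho$ is the total space of an oriented bundle over $M'$, then the dual of the zero section is the Thom class. So $e(\rho)$ is the Euler class of the bundle, up to sign.

Since $H^r_c(E_\rho;\Z)\cong\Z$, the divisibility of $e(\rho)$ modulo torsion is a homeomorphism invariant of $E_\rho$. It takes distinct values on $\rho_1,\dots,\rho_s$. This proves the first assertion.

Next we check that $e(\rho)$ is locally constant. Choose a compact convex neighborhood $W\subset E_\rho$ of the convex core, with smooth, strictly convex boundary. By the Ehresmann--Thurston principle, every $\rho'$ near $\rho$ is the holonomy of a nearby hyperbolic metric on $W$. The boundary is still convex in this metric. So $W$ embeds in $E_{\rho'}$ by an orientation-preserving map that induces the identity of $\Ga'$; see \cite[Ch.\ I.1, I.2]{CEG87}. Both $e(\rho)$ and $e(\rho')$ are then the image of $[M']$ under $H_k(W)\cong H^r(W,\partial W)\to H^r(W)$.

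If $\rho$ is Fuchsian, then $E_\rho$ is a flat $\SO(r)$-bundle, so $e(\rho)$ vanishes rationally. The classes $0,\pm e,\dots,\pm se$ are distinct in rational cohomology, and they remain distinct on finite covers. The remaining assertions follow.
\end{proof}

Our method needs totally geodesic hypersurfaces, and for $r<k$ it only produces Euler classes that are products of degree-one classes. In general, the Euler class of a hyperbolic bundle of even rank over a hyperbolic manifold satisfies $e^2=p_{r/2}=0$ rationally. We do not know whether this is the only restriction, up to scaling and finite covers.

\begin{qu}
Let $M$ be a closed hyperbolic manifold, let $r\ge2$ be even, and let $e\in H^r(M;\Q)$ satisfy $e^2=0$. Does some nonzero rational multiple of $e$ pull back to the Euler class of a hyperbolic bundle over a finite cover of $M$?
\end{qu}

\begin{thebibliography}{BHW11}

\bibitem[And87]{And87}
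M.~T. Anderson.
Metrics of negative curvature on vector bundles.
{\em Proc. Amer. Math. Soc.}, 99:357--363, 1987.

\bibitem[Bel97]{Bel97}
I.~Belegradek.
Some curious Kleinian groups and hyperbolic 5-manifolds.
{\em Transform. Groups}, 2:3--29, 1997.

\bibitem[Bel98]{Bel98}
I.~Belegradek.
Intersections in hyperbolic manifolds.
{\em Geom. Topol.}, 2:117--144, 1998.

\bibitem[Bel20]{Bel20}
I.~Belegradek.
Hyperbolization and regular neighborhoods.
arXiv:2011.01320, 2020.

\bibitem[BHW11]{BHW11}
N.~Bergeron, F.~Haglund, and D.~T. Wise.
Hyperplane sections in arithmetic hyperbolic manifolds.
{\em J. Lond. Math. Soc. (2)}, 83:431--448, 2011.

\bibitem[Bro23]{Bro23}
S.~Bronstein.
Almost-Fuchsian structures on disk bundles over a surface.
arXiv:2305.06665, 2023.

\bibitem[CDP90]{CDP90}
M.~Coornaert, T.~Delzant, and A.~Papadopoulos.
{\em G\'eom\'etrie et th\'eorie des groupes}.
Lecture Notes in Math. 1441. Springer, 1990.

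\bibitem[CEG87]{CEG87}
R.~D. Canary, D.~B.~A. Epstein, and P.~Green.
Notes on notes of Thurston.
In {\em Analytical and geometric aspects of hyperbolic space}, London Math. Soc. Lecture Note Ser. 111, pages 3--92. Cambridge Univ. Press, 1987.

\bibitem[GLT88]{GLT88}
M.~Gromov, H.~B. Lawson, Jr., and W.~Thurston.
Hyperbolic 4-manifolds and conformally flat 3-manifolds.
{\em Publ. Math. IH\'ES}, 68:27--45, 1988.

\bibitem[JM87]{JM87}
D.~Johnson and J.~J. Millson.
Deformation spaces associated to compact hyperbolic manifolds.
In {\em Discrete groups in geometry and analysis}, Progr. Math. 67, pages 48--106. Birkh\"auser, 1987.

\bibitem[Kap89]{Kap89}
M.~Kapovich.
Flat conformal structures on three-dimensional manifolds: the existence problem. I.
{\em Sibirsk. Mat. Zh.}, 30:60--73, 1989.

\bibitem[Kui88]{Kui88}
N.~H. Kuiper.
Hyperbolic 4-manifolds and tesselations.
{\em Publ. Math. IH\'ES}, 68:47--76, 1988.

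\bibitem[Mil76]{Mil76}
J.~J. Millson.
On the first Betti number of a constant negatively curved manifold.
{\em Ann. of Math. (2)}, 104:235--247, 1976.

\bibitem[Mon26]{Mon26}
C.~D. Monroe.
Branched bending in finite-volume hyperbolic manifolds.
arXiv:2604.22004, 2026.

\bibitem[MR80]{MR80}
J.~J. Millson and M.~S. Raghunathan.
Geometric construction of cohomology for arithmetic groups. I.
In {\em Geometry and analysis}, pages 103--123. Indian Acad. Sci., Bangalore, 1980.

\bibitem[MST23]{MST23}
D.~Monclair, J.-M. Schlenker, and N.~Tholozan.
Gromov--Thurston manifolds and anti-de Sitter geometry.
Preprint, 2023.

\bibitem[O'M00]{OM00}
O.~T. O'Meara.
{\em Introduction to quadratic forms}.
Classics in Mathematics. Springer, 2000.

\bibitem[Tsh21]{Tsh21}
B.~Tshishiku.
Geometric cycles and characteristic classes of manifold bundles. With an appendix by M.~Krannich.
{\em Comment. Math. Helv.}, 96:1--45, 2021.

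\bibitem[Uhl83]{Uhl83}
K.~K. Uhlenbeck.
Closed minimal surfaces in hyperbolic 3-manifolds.
In {\em Seminar on minimal submanifolds}, Ann. of Math. Stud. 103, pages 147--168. Princeton Univ. Press, 1983.

\end{thebibliography}

\end{document}
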